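\documentclass[11pt,reqno]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{indentfirst}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\vol}{vol}

\begin{document}

\title{Finitely many curvature inequalities force rational ellipticity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Bott--Grove--Halperin conjecture predicts that nonnegative sectional curvature makes a closed simply connected manifold rationally elliptic. Nonnegative sectional curvature is the first of a sequence of pointwise inequalities on the curvature tensor and its derivatives, all of which hold when the Grauert tube is entire. We prove that finitely many of them imply rational ellipticity, for metrics that need only be smooth. The number required is polynomial in the dimension and logarithmic in the pinching of the Ricci curvature. For Einstein metrics it depends on the dimension alone.
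\end{abstract}

\section{Introduction}

This paper is concerned with the following problem of Bott, Grove and Halperin \cite{BB,GH}.

\medskip
Conjecture: If a closed simply connected manifold carries a metric of nonnegative sectional curvature, then it is rationally elliptic.
\medskip

A closed simply connected manifold $M$ is \emph{rationally elliptic} if $\pi_*(M)\otimes\QQ$ has finite dimension, and \emph{rationally hyperbolic} otherwise. For a field $F$ we write
$$B_k(M;F)=\sum_{j=0}^k\dim H_j(\Omega M;F),$$
where $\Omega M$ is the based loop space. The sequence $B_k(M;\QQ)$ grows polynomially in the elliptic case and exponentially in the hyperbolic case \cite{FHT}.

The conjecture is known for manifolds with an isometric action of cohomogeneity at most two \cite{GH2,GWY}. Chen \cite{Ch} proved it for real analytic metrics with entire Grauert tube. Vanishing topological entropy of the geodesic flow also implies ellipticity \cite{P}, and the entropy has recently been shown to vanish for analytically integrable flows \cite{CJ,LLZ}. None of these hypotheses is a condition on the curvature at a point. The classical pointwise conditions that imply ellipticity, such as quarter pinching or nonnegative curvature operator, admit only the topological types of symmetric spaces.

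Here we derive ellipticity from a pointwise condition of finite order that holds on every biquotient. Along a unit speed geodesic $\gamma$, let
$$K(t,s)\colon \gamma'(s)^\perp\longrightarrow\gamma'(t)^\perp$$
be the differential of $\exp_{\gamma(s)}$ at $(t-s)\gamma'(s)$, written as a matrix in a parallel orthonormal frame.

\begin{defn}\label{def}
A Riemannian manifold is \emph{nonnegatively curved to order $N\ge1$} if, along every unit speed geodesic, the symmetric block matrix
$$[K]_N=\Big(\frac{\partial_t^i\partial_s^jK}{i!\,j!}\Big|_{s=t}\Big)_{0\le i,j\le N}$$
is positive semidefinite.
\end{defn}

The entries of $[K]_N$ are universal polynomials in the Jacobi operator $R=R(\cdot,\gamma')\gamma'$ and its first $2N-2$ derivatives along $\gamma$. The condition is scale invariant, and each order implies the lower ones. Order one says that $R\ge 0$, which is the hypothesis of the conjecture. Order two says that
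\begin{equation}\label{two}
\begin{pmatrix}60R&15R'\\ 15R'&4R^2+3R''\end{pmatrix}\ge0 .
\end{equation}

Throughout the paper $M$ is closed, connected and smooth, of dimension $n\ge2$. Our main result is the following.

\begin{thm}\label{main}
Let $M$ have $\Ric\ge n-1$ and be nonnegatively curved to order $N$. The universal cover of $M$ is rationally elliptic in each of the following cases:
\begin{enumerate}
\item[(a)] $\sec\le\Lambda$ and $N\ge 10^5\,n^{10}\log(n\Lambda)$;
\item[(b)] $\vol M\ge v\vol S^n$, with $v>0$, and $N\ge 900\,n\log^2(n^n/v)$.
\end{enumerate}
\end{thm}

Case (a) assumes no lower bound on the volume, and case (b) no upper bound on the curvature. Since $\sec\ge0$, an upper bound for $\Ric$ can serve as $\Lambda$. We have not tried to optimize the constants.

\begin{rem}
Every order passes to products and to the bases of Riemannian submersions, and holds for metrics with entire Grauert tube (Proposition \ref{examples}). A finite order is much more flexible than an entire tube. It holds on a whole $C^{2N}$ neighbourhood of the round metric. On $S^2$ that neighbourhood contains metrics of positive topological entropy \cite{KW}. For these the average number of geodesics between two points grows exponentially with the length \cite{Ma}, so the polynomial count on which \cite{Ch} rests is no longer available.
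\end{rem}

Case (a) follows from an estimate that needs no Ricci bound and holds over every field. In it, $L$ denotes the constant in Gromov's linear bound for the length of the loops carrying the homology of $\Omega M$; see Lemma \ref{morse}.

\begin{thm}\label{growth}
Let $M$ be simply connected and nonnegatively curved to order $N$, with $\sec\le\Lambda$. Put $\lambda=L\sqrt\Lambda$. Then for every field $F$,
$$\limsup_{k\to\infty}\frac{\log B_k(M;F)}{k}\le\frac{6n\log(3+\lambda N)}{N}.$$
If $N>2400\,n^{10}\log(3+\lambda N)$, then $M$ is rationally elliptic.
\end{thm}

Letting $N\to\infty$ recovers the ellipticity theorem of \cite{Ch}. For Einstein metrics the required order is fixed by the dimension.

\begin{cor}\label{einstein}
Let $M$ be an Einstein manifold of positive scalar curvature which is nonnegatively curved to order $N\ge 2\cdot10^5\,n^{10}\log n$. Then its universal cover is rationally elliptic. For these manifolds, and for all those in Theorem \ref{main},
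$$\chi(M)\ge0\qquad\text{and}\qquad \dim H_*(M;\QQ)\le2^n.$$
\end{cor}

\begin{proof}
Scale so that $\Ric=n-1$. As $\sec\ge0$, we have $\sec\le n$, and Theorem \ref{main}(a) applies with $\Lambda=n$. The two inequalities hold for the universal cover because it is elliptic \cite[\S32]{FHT}. The covering is finite, so they descend to $M$.
\end{proof}

The same approach shows that a Grauert tube of large finite radius is enough.

\begin{thm}\label{tube}
Let $M$ be real analytic with $\Ric\ge n-1$. If the adapted complex structure exists on $\{w\in TM:|w|<2000\,n^{10}\}$, then the universal cover of $M$ is rationally elliptic.
\end{thm}

We do not prove the conjecture itself, which asserts that order one suffices. We also do not know whether the dependence on $\Lambda$ or $v$ in Theorem \ref{main} can be removed.

The proofs use the counting method of Berger and Bott \cite{BB}, with geodesics sorted by Morse index as well as by length. The key step extends Rauch's theorem past conjugate points:
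\begin{equation}\label{key}
\text{order $N$ implies $\|K(t,s)\|\le1$ on every segment of index less than $N$.}
\end{equation}
Cutting a geodesic of index $k$ into $O(k/N)$ such segments bounds the exponential growth rate of $B_k$ by a quantity that tends to zero with $1/N$. On the other hand, for a rationally hyperbolic $n$-manifold this rate is at least $1/(400n^9)$.

Several ingredients come from earlier work. Lempert and Sz\H{o}ke \cite{LS,Sz} associated a matrix valued Pick function with each geodesic of an entire tube and deduced curvature inequalities from it. Chen \cite{Ch} used that function to count geodesics. In terms of it, Definition \ref{def} is the matrix form of the Dobsch--Donoghue criterion for matrix monotone functions of finite order \cite{Do}. The use of divided differences of $q^2f$, for polynomials $q$, follows Hein\"avaara's treatment of that criterion \cite{He}; we adapt it to functions with poles. The lower bound on the growth rate is an effective version of an argument of F\'elix and Halperin \cite{FH}.

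\section{Jacobi fields and curvature of higher order}

In this section we set up notation and give the basic properties of Definition \ref{def}.

Fix a unit speed geodesic $\gamma\colon\RR\to M$, and identify its normal spaces with $\RR^{n-1}$ by a parallel orthonormal frame. Let $H(t,s)$ be the matrix solution of
$$\partial_t^2H+R(t)H=0,\qquad H(s,s)=0,\qquad \partial_tH(s,s)=I .$$
Then $K(t,s)=H(t,s)/(t-s)$ is smooth and $K(t,t)=I$.

Choose $a\in\RR$. Let $X$ be the matrix solution of the Jacobi equation with $X(a)=I$ and $X'(a)=0$, and let $Y=H(\cdot,a)$. The fundamental matrix $\Phi=\left(\begin{smallmatrix}X&Y\\X'&Y'\end{smallmatrix}\right)$ is symplectic, and $H(t,s)$ is the upper right block of $\Phi(t)\Phi(s)^{-1}$. Therefore
$$H(t,s)=Y(t)X(s)^T-X(t)Y(s)^T .$$
In particular $K(t,s)^T=K(s,t)$. Putting $t=s$ shows that
$$f=X^{-1}Y\qquad\text{and}\qquad G=-Y^{-1}X$$
are symmetric wherever they are defined, and we obtain
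\begin{equation}\label{loewner}
K(t,s)=X(t)\,\frac{f(t)-f(s)}{t-s}\,X(s)^T=Y(t)\,\frac{G(t)-G(s)}{t-s}\,Y(s)^T .
\end{equation}
On the diagonal this gives $G'=(Y^TY)^{-1}>0$.

With $u=t-s$, the Jacobi equation yields the expansion
$$K(t,s)=I-\frac{u^2}{6}R+u^4\Big(\frac{R^2}{120}-\frac{R''}{240}\Big)+O(u^5),$$
where $R$ and $R''$ are evaluated at $(t+s)/2$. Hence
$$[K]_2=\begin{pmatrix}I&0&-R/6\\0&R/3&R'/12\\-R/6&R'/12&R^2/20+R''/60\end{pmatrix}.$$
So order one means $\sec\ge0$. Taking the Schur complement of $I$ gives \eqref{two}.

Define $[Q]_N$ in the same way for any smooth kernel $Q(t,s)$. If $P$ is a smooth matrix function, possibly rectangular, then the Leibniz rule gives
\begin{equation}\label{cong}
[P(t)Q(t,s)P(s)^T]_N=\mathcal T\,[Q]_N\,\mathcal T^T
\end{equation}
for a block triangular matrix $\mathcal T$ with diagonal blocks $P(t)$.

We need the following facts about adapted complex structures; see \cite{LS,Sz} and \cite[\S3]{Ch}. Suppose that the adapted structure exists on $\{w\in TM:|w|<\rho\}$, where $0<\rho\le\infty$. Then $f$ extends meromorphically to the strip $|\mathrm{Im}\,\zeta|<\rho$. Its poles are real, and $\mathrm{Im}\,f(\zeta)>0$ for $0<\mathrm{Im}\,\zeta<\rho$. We also use Pick's theorem: if $\mathcal F$ is a holomorphic matrix function on the upper half plane with $\mathrm{Im}\,\mathcal F\ge0$, then
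\begin{equation}\label{pick}
\Big(\frac{\mathcal F(z_i)-\mathcal F(z_j)^*}{z_i-\bar z_j}\Big)_{i,j}\ge0
\end{equation}
for every finite set of points $z_i$ in the upper half plane.

\begin{prop}\label{examples}
\begin{enumerate}
\item[(1)] Nonnegative curvature to order $N$ passes to Riemannian products and to the bases of Riemannian submersions.
\item[(2)] Compact symmetric spaces, quotients of compact Lie groups with bi-invariant metrics by free isometric actions, and manifolds with entire Grauert tube are nonnegatively curved to every order.
\item[(3)] Every metric sufficiently $C^{2N}$-close to a symmetric metric of positive curvature is nonnegatively curved to order $N$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Including the direction $\gamma'$ adds the constant kernel $1$ to $K$, which does not affect semidefiniteness. With this convention the kernel of a product is a direct sum of linear reparametrizations of the kernels of the factors.

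Now let $p\colon M\to B$ be a Riemannian submersion and let $\gamma$ be horizontal. We have $\exp^B(dp\,w)=p(\exp^M w)$ for horizontal $w$. Differentiating gives $K_B(t,s)=P(t)K_M(t,s)P(s)^T$, where $P(t)$ is $dp$ restricted to $\gamma'(t)^\perp$. Apply \eqref{cong}.

(2) In a compact symmetric space $R\ge0$ is constant, and
$$K(t,s)=\frac12\int_{-1}^1e^{i\tau(t-s)\sqrt R}\,d\tau .$$
The value of the quadratic form $[K]_N$ at $(c_0,\dots,c_N)$ is therefore
\begin{equation}\label{sym}
\frac12\int_{-1}^1\Big|\sum_{j=0}^N\frac{(i\tau\sqrt R)^j}{j!}\,c_j\Big|^2d\tau\ge0 .
\end{equation}
This covers bi-invariant metrics, and (1) covers their quotients.

If the tube is entire, apply \eqref{pick} to $f$ and let the $z_i$ tend to real points where $X$ is invertible. By \eqref{loewner} and continuity, $(K(t_i,t_j))_{i,j}\ge0$ for all real $t_0,\dots,t_N$. Taking divided differences in both variables and letting the points coalesce gives $[K]_N\ge0$.

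(3) If $R>0$, then \eqref{sym} is positive unless all $c_j$ vanish. Moreover $[K]_N$ depends continuously on the unit vector $\gamma'$ and on the $2N$-jet of the metric.
\end{proof}

\section{The exponential map beyond conjugate points}

In this section we prove \eqref{key} and derive bounds along arbitrarily long geodesics.

Write $\ind[s,t]$ for the Morse index of $\gamma|_{[s,t]}$, the number of points of $(s,t)$ conjugate to $s$, counted with multiplicity. The index does not decrease when the segment is enlarged. It is at least the sum of the indices of any subsegments with disjoint interiors.

\begin{lem}\label{pole}
Let $p\ne a$ be conjugate to $a$. Near $p$, the function $G(x)+C/(x-p)$ is smooth for some symmetric matrix $C\ge0$.
\end{lem}

\begin{proof}
Let $E=\ker Y(p)$. The map $Y'(p)$ is injective on $E$. Since $Y^TY'$ is symmetric, it sends $E$ into the orthogonal complement of the image of $Y(p)$.

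Let $D(x)$ act as $(x-p)^{-1}$ on $E$ and as the identity on $E^\perp$. Then $YD$ extends smoothly to $p$ and is invertible there. Thus $(x-p)Y^{-1}=(x-p)D\,(YD)^{-1}$ is smooth near $p$, and so is $(x-p)G$. Call its value at $p$ minus $C$. Then $C=\lim_{x\to p}(x-p)^2G'(x)\ge0$.
\end{proof}

\begin{lem}\label{convex}
Suppose that $M$ is nonnegatively curved to order $r$, and let $q$ be an $\RR^{n-1}$-valued polynomial of degree at most $r$. Then
$$(q^TGq)^{(2r+1)}\ge0$$
wherever $Y$ is invertible.
\end{lem}

\begin{proof}
Fix such a point $t$ and put $G_j=G^{(j)}(t)/j!$. For the kernel $Q(t,s)=(G(t)-G(s))/(t-s)$, the matrix $[Q]_r$ is $(G_{i+j+1})_{0\le i,j\le r}$. By \eqref{loewner} and \eqref{cong} with $P=Y^{-1}$, it is positive semidefinite.

Write $q(x)=\sum_{i=0}^rc_i(x-t)^{r-i}$. The Taylor coefficient of $(x-t)^{2r+1}$ in $q^TGq$ is $\sum_{i,j}c_i^TG_{i+j+1}c_j$, which is nonnegative.
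\end{proof}

\begin{prop}\label{rauch}
Let $M$ be nonnegatively curved to order $N$. If $s<t$ and $\ind[s,t]\le N-1$, then
$$\|H(t,s)\|=\|H(s,t)\|\le t-s .$$
\end{prop}

\begin{proof}
By decreasing $t$ slightly and using continuity, we may assume that $t$ is not conjugate to $s$. Choose $a<s$ close to $s$. Then $\ind[a,t]=\ind[s,t]$, and $Y(s)$ and $Y(t)$ are invertible. Let $p_1,\dots,p_m$ be the distinct points of $(s,t)$ conjugate to $a$, so that $m+1\le N$. Let $C_1,\dots,C_m\ge0$ be the corresponding matrices from Lemma \ref{pole}.

Given $b,c\in\RR^{n-1}$, put
$$\omega(x)=(x-s)(x-t)\prod_{l=1}^m(x-p_l),\qquad r(x)=\frac{b}{x-s}+\frac{c}{x-t}.$$
Then $q=\omega r$ is a polynomial of degree at most $m+1$ which vanishes at each $p_l$. By Lemma \ref{pole}, $\varphi=q^TGq$ is smooth on $[s,t]$. By Lemma \ref{convex} and continuity, $\varphi^{(2m+3)}\ge0$ on $[s,t]$.

Let $\Delta$ be the divided difference of $\varphi$ at the $2m+4$ nodes obtained by taking each zero of $\omega$ twice. The mean value theorem for divided differences gives
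$$\Delta=\frac{\varphi^{(2m+3)}(\xi)}{(2m+3)!}\ge0$$
for some $\xi\in[s,t]$. On the other hand $\varphi/\omega^2=r^TGr$, so the formula for a divided difference with double nodes gives
\begin{align*}
\Delta&=\sum_{\omega(z)=0}\frac{d}{dx}\Big|_{x=z}\Big((x-z)^2\,r(x)^TG(x)r(x)\Big)\\
&=b^TG'(s)b+c^TG'(t)c+2\,c^T\,\frac{G(t)-G(s)}{t-s}\,b-\sum_{l=1}^m r(p_l)^TC_l\,r(p_l).
\end{align*}
Each conjugate point contributes a nonpositive term. Hence the sum of the first three terms is nonnegative.

Now take $b=Y(s)^Tu$ and $c=Y(t)^Tw$. By \eqref{loewner} we get
$$|u|^2+|w|^2+2\,w^TK(t,s)u\ge0$$
for all $u$ and $w$. This says that $\|K(t,s)\|\le1$.
\end{proof}

For $N=1$ this is Rauch's theorem. For longer geodesics we apply it on overlapping segments.

\begin{prop}\label{long}
Let $M$ be nonnegatively curved to order $N$, with $\sec\le1$. If $\ind[0,\sigma]\le k$, then for every $A\ge1$,
$$\|H(\sigma,0)\|\le A^{3k/N+1}\,e^{3\sigma/A}.$$
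\end{prop}

\begin{proof}
Segments of length less than $\pi$ contain no conjugate points. For $\sigma\le1$ the claim therefore follows from Proposition \ref{rauch}. Assume $\sigma>1$.

For a normal Jacobi field $J$ put $\|J\|_s=\max(|J(s)|,|J(s+1)|)$. We have
$$J(\tau)=H(\tau,s)H(s+1,s)^{-1}J(s+1)+H(\tau,s+1)H(s,s+1)^{-1}J(s),$$
because both sides are Jacobi fields and they agree at $s$ and $s+1$. By Rauch's theorem for $\sec\le1$, the two inverses have norm at most $1/\sin1<3/2$. Proposition \ref{rauch} then gives
\begin{equation}\label{step}
|J(\tau)|\le3(t-s)\|J\|_s\quad\text{for }\tau\in[s,t],
\end{equation}
provided that $t\ge s+1$ and $\ind[s,t]\le N-1$.

Define integers $0=s_0<s_1<\dots<s_m$, with $s_i+1<\sigma$, as follows. If $\ind[s_i,\sigma]\le N-1$, stop and put $m=i$. Otherwise let $s_{i+1}$ be the largest integer $s$ such that $\ind[s_i,s+1]\le N-1$. Since $\ind[s_i,s_i+2]=0$, we have $s_{i+1}\ge s_i+1$. Since $\ind[s_i,\sigma]\ge N$, we have $s_{i+1}+1<\sigma$.

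For $i<m$ the segment $I_i=[s_i,\min(s_{i+1}+2,\sigma)]$ has index at least $N$. The segments $I_0,I_3,I_6,\dots$ have disjoint interiors, because $s_{i+3}\ge s_{i+1}+2$. Hence
$$m\le 3k/N .$$

Put $\ell_i=s_{i+1}+1-s_i$ for $i<m$, and $\ell_m=\sigma-s_m$. Then $\sum_i\ell_i=\sigma+m\le2\sigma$. Let $J=H(\cdot,0)u$ with $|u|=1$, so that $\|J\|_0\le1$. By \eqref{step},
$$\|J\|_{s_{i+1}}\le3\ell_i\|J\|_{s_i}\quad(i<m),\qquad |J(\sigma)|\le3\ell_m\|J\|_{s_m}.$$
Using $y\le e^{y/e}$ we conclude that
$$|J(\sigma)|\le A^{m+1}\prod_{i=0}^m\frac{3\ell_i}{A}\le A^{m+1}e^{6\sigma/(eA)}\le A^{3k/N+1}e^{3\sigma/A}.\qedhere$$
\end{proof}

For a tube of finite radius there is a direct estimate.

\begin{prop}\label{strip}
Suppose that the adapted complex structure exists on $\{|w|<\rho\}$, and put $\alpha=\pi/(2\rho)$. Then $\|H(t,s)\|\le\alpha^{-1}\sinh(\alpha|t-s|)$.
\end{prop}

\begin{proof}
The function $\psi(\zeta)=\tanh(\alpha\zeta)$ maps the strip $0<\mathrm{Im}\,\zeta<\rho$ conformally onto the upper half plane. Apply \eqref{pick} to $f\circ\psi^{-1}$ at two points tending to $\psi(t)$ and $\psi(s)$, where $t\ne s$ and $X(t),X(s)$ are invertible. Multiply the resulting matrix on the left by $\mathrm{diag}\big(\sqrt{\psi'(t)}X(t),\sqrt{\psi'(s)}X(s)\big)$ and on the right by its transpose. By \eqref{loewner} we obtain a positive semidefinite matrix with diagonal blocks $I$ and off-diagonal block
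$$\frac{\sqrt{\psi'(t)\psi'(s)}}{\psi(t)-\psi(s)}\,H(t,s)=\frac{\alpha}{\sinh\alpha(t-s)}\,H(t,s).$$
This block has norm at most $1$. The remaining values of $t$ and $s$ follow by continuity.
\end{proof}

\section{Loop space homology of rationally hyperbolic manifolds}

In this section $M$ is simply connected and rationally hyperbolic. We bound $B_k(M;\QQ)$ from below in terms of $n$ and $k$ only.

Let $(\Lambda V,d)$ be the minimal Sullivan model of $M$; in this section only, $\Lambda$ denotes the free graded commutative algebra. Put $a_j=\dim V^j=\dim\pi_j(M)\otimes\QQ$. We use three standard results.

\begin{enumerate}
\item[(i)] $H_*(\Omega M;\QQ)$ is the universal enveloping algebra of $\pi_*(\Omega M)\otimes\QQ$, and so has a Poincar\'e--Birkhoff--Witt basis \cite[\S21]{FHT}. In particular $B_k(M;\QQ)\ge a_{k+1}$.
\item[(ii)] Any $n$ consecutive integers, all at least $2$, include some $j$ with $a_j\ne0$. This is Halperin's theorem on gaps \cite[\S33]{FHT}.
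\item[(iii)] For $k\ge2$, the quotient model $(\Lambda V^{\ge k},\bar d)$ has Lusternik--Schnirelmann category at most $\mathrm{cat}\,M\le n/2$. This is the mapping theorem \cite[\S\S28--29]{FHT}. In particular, any product of $n$ cocycles of positive degree in this model is exact.
\end{enumerate}

\begin{lem}\label{finite}
For every $m\ge1$ we have $B_{nm^2}(M;\QQ)\ge2^m$.
\end{lem}

\begin{proof}
By (ii) there are nonzero homogeneous $x_1,\dots,x_m\in\pi_*(\Omega M)\otimes\QQ$ with $(i-1)n<\deg x_i\le in$. By (i), the ordered products over the $2^m$ subsets of $\{x_1,\dots,x_m\}$ are linearly independent. They have degree at most $nm(m+1)/2\le nm^2$.
\end{proof}

Write $V^{[k,k']}$ for the sum of the $V^j$ with $k\le j\le k'$.

\begin{lem}\label{power}
Let $2\le k\le k'\le2k-2$, and suppose that $A=\dim V^{[k,k']}\ge2n$. Then for some $l$ with $2\le l\le n$,
$$\dim V^{[lk-1,\,lk'-1]}\ge\frac1n\Big(\frac{A}{2n}\Big)^l .$$
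\end{lem}

\begin{proof}
Put $U=V^{[k,k']}$ and $W_l=V^{[lk-1,\,lk'-1]}$. Decomposable elements of $\Lambda V^{\ge k}$ have degree at least $2k$, so $\bar dU=0$. By (iii), every element of $\Lambda^nU$ is exact.

Let $p\colon\Lambda V^{\ge k}\to\Lambda U$ be the algebra map that fixes $U$ and kills $V^{>k'}$. Applying $p$ to a relation $u=\bar d\eta$ shows that $\Lambda^nU$ lies in the ideal of $\Lambda U$ generated by the elements $p(\bar dw)$, $w\in V^{>k'}$. For homogeneous $w$, the component of $p(\bar dw)$ in $\Lambda^lU$ vanishes unless $l\ge2$ and $w\in W_l$. Comparing components of word length $n$ gives
\begin{equation}\label{ideal}
\dim\Lambda^nU\le\sum_{l=2}^n\dim W_l\cdot\dim\Lambda^{n-l}U .
\end{equation}

Fix a homogeneous basis of $U$. A monomial of length $i$ can be multiplied by at least $A-i$ basis elements that do not occur in it. Each monomial of length $i+1$ arises in this way at most $i+1$ times. So for $i<n$,
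$$\dim\Lambda^{i+1}U\ge\frac{A-i}{i+1}\dim\Lambda^iU\ge\frac{A}{2n}\dim\Lambda^iU .$$
Substituting in \eqref{ideal} gives $1\le\sum_{l=2}^n(2n/A)^l\dim W_l$. One of the terms is at least $1/n$.
\end{proof}

\begin{prop}\label{gap}
If $M$ is rationally hyperbolic, then
$$\limsup_{k\to\infty}\frac{\log B_k(M;\QQ)}{k}\ge\frac1{400\,n^9}.$$
\end{prop}

\begin{proof}
We first find a single degree with many generators. Put $A_0=192n^7$ and $k=nA_0+1$. By (ii), $\dim V^{[k,2k-2]}\ge A_0$. Apply Lemma \ref{power} with $k'=2k-2$. The interval of degrees that it provides contains at most $lk$ integers, each at most $2nk\le400n^9$. Hence there is $j_0\le400n^9$ with
$$a_{j_0}\ge\frac1{nlk}\Big(\frac{A_0}{2n}\Big)^l\ge\frac1{2nk}\Big(\frac{A_0}{2n}\Big)^2\ge\frac{A_0}{16n^4}=12n^3 .$$

Now put $b_j=a_j/(4n^3)$, so that $b_{j_0}\ge3$. Whenever $b_j\ge3$, Lemma \ref{power} with $k=k'=j$ gives some $l\ge2$ with
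$$b_{lj-1}\ge\frac{(2n^2b_j)^l}{4n^4}\ge b_j^{\,l}.$$
Thus $j'=lj-1>j$ satisfies $b_{j'}\ge3$ and $(\log b_{j'})/j'\ge(\log b_j)/j$. Starting from $j_0$, we obtain infinitely many $j$ with $(\log a_j)/j\ge1/j_0$. The claim follows from (i).
\end{proof}

\section{Counting geodesics of bounded index}

In this section we prove Theorems \ref{main}, \ref{growth} and \ref{tube}. The hypotheses of Theorems \ref{main} and \ref{tube} pass to the universal cover, which is compact by Myers' theorem. So we assume that $M$ is simply connected.

Let $n_{T,k}(x,y)$ be the number of geodesics from $x$ to $y$ of length at most $T$ and index at most $k$.

\begin{lem}\label{morse}
There is $L>0$ such that, for every field $F$, every $k\ge0$, every $x\in M$ and almost every $y\in M$,
$$B_k(M;F)\le n_{L(k+1),k}(x,y).$$
If $\Ric\ge n-1$, one can take $L=\pi$.
\end{lem}

\begin{proof}
For almost every $y$, all geodesics from $x$ to $y$ are nondegenerate. By Gromov's theorem \cite{Gr}, \cite[Chapter 5]{P}, there is $L$ such that the paths from $x$ to $y$ of length at most $L(k+1)$ carry all the homology of the path space in degrees at most $k$. The Morse inequalities for this sublevel set give the first claim.

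If $\Ric\ge n-1$, a geodesic longer than $\pi(k+1)$ splits into $k+1$ segments of positive index. So every geodesic of index at most $k$ has length at most $\pi(k+1)$. Now use the Morse inequalities for the whole path space.
\end{proof}

Integrate over $y$ and apply the area formula to $\exp_x$, as in \cite{BB}. We obtain
\begin{equation}\label{count}
B_k(M;F)\,\vol M\le\int_{S_xM}\int_0^{L(k+1)}\mathbf 1_{\{\ind[0,\sigma]\le k\}}\,\|H_\theta(\sigma,0)\|^{n-1}\,d\sigma\,d\theta .
\end{equation}
Here $S_xM$ is the unit sphere of $T_xM$, and $H_\theta$ and the index refer to the geodesic with initial velocity $\theta$.

\begin{proof}[Proof of Theorem \ref{growth}]
Rescale so that $\Lambda=1$ and $L=\lambda$. Apply Proposition \ref{long} with $A=3+\lambda N$. For $\sigma\le\lambda(k+1)$ we have $3\sigma/A\le3(k+1)/N$. So \eqref{count} gives
$$B_k(M;F)\le\frac{\vol S^{n-1}}{\vol M}\,\lambda(k+1)\Big(A^{3k/N+1}e^{3(k+1)/N}\Big)^{n-1}.$$
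Since $\log A>1$,
$$\limsup_{k\to\infty}\frac{\log B_k(M;F)}k\le\frac{3(n-1)(\log A+1)}{N}\le\frac{6n\log A}{N}.$$
If $N>2400\,n^{10}\log A$, the right side is less than $1/(400n^9)$. By Proposition \ref{gap}, $M$ is then rationally elliptic.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) We have $\Lambda\ge1$, and Lemma \ref{morse} allows $\lambda=\pi\sqrt\Lambda$. Put $\beta=\log(n\Lambda)\ge\log2$. Lowering the order if necessary, we may assume that $N=\lceil10^5n^{10}\beta\rceil$. Then
$$3+\lambda N\le4\sqrt\Lambda\,N\le8\cdot10^5(n\Lambda)^{11},$$
so $\log(3+\lambda N)\le31\beta$. As $2400\cdot31<10^5$, Theorem \ref{growth} applies.

(b) For $k\le N-1$, Proposition \ref{rauch} bounds the integrand in \eqref{count} by $\sigma^{n-1}$. Thus
\begin{equation}\label{poly}
B_k(M;F)\le\frac{\omega_n\,L^n(k+1)^n}{\vol M}\qquad(k\le N-1),
\end{equation}
where $\omega_n$ is the volume of the Euclidean unit ball. Take $L=\pi$. Since $\omega_n\le\vol S^n$, the right side is at most $(\pi(k+1))^n/v$.

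By Bishop's theorem $v\le1$. Put $\beta=\log(n^n/v)$, so that $\beta\ge n\log2>1$. Let $m=\lceil28\beta\rceil\le29\beta$ and $k=nm^2$. Then $k\le841n\beta^2\le N-1$. If $M$ were rationally hyperbolic, Lemma \ref{finite} and \eqref{poly} would give
\begin{align*}
m\log2&\le n\log(2\pi nm^2)+\log(1/v)\\
&\le n\log(2\pi)+3\beta+2n\log(m/n)\\
&\le 6n+3\beta+m/4\ \le\ 12\beta+m/4 .
\end{align*}
In the last line we used $\log y\le2+y/8$. This is impossible, because $m\ge28\beta$ and $28(\log2-1/4)>12$.
\end{proof}

\begin{rem}
If $M$ is nonnegatively curved to every order, then \eqref{poly} holds for all $k$. This recovers the polynomial growth over every field proved in \cite{Ch} for entire tubes.
\end{rem}

\begin{proof}[Proof of Theorem \ref{tube}]
Put $\rho=2000n^{10}$. Proposition \ref{strip} and \eqref{count}, with $L=\pi$, give
$$\limsup_{k\to\infty}\frac{\log B_k(M;\QQ)}k\le\frac{(n-1)\pi^2}{2\rho}<\frac1{400n^9}.$$
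Now apply Proposition \ref{gap}.
\end{proof}

We finish with two examples that show the scope of Proposition \ref{rauch}.

\medskip
Case 1: The unit sphere. Here $K(t,s)=\frac{\sin(t-s)}{t-s}\,I$. Every order holds, and $\|K\|\le1$ on segments of any index.

\medskip
Case 2: The Euclidean cone over a round sphere of radius $1/\nu$, in dimension $n\ge3$, where $N<\nu<N+1$. Take a geodesic at distance $1$ from the vertex. The Jacobi equation splits into one flat equation and $n-2$ scalar equations with
$$R(t)=\frac{\nu^2-1}{(1+t^2)^2},\qquad K(t,s)=\frac{\sin\nu u}{\nu\sin u},\qquad u=\arctan t-\arctan s .$$
Consider one of these scalar equations. If $\nu$ were an integer, $K$ would be the characteristic function of the uniform measure on $\{1-\nu,3-\nu,\dots,\nu-1\}$. The moments of this measure are polynomials in $\nu$. For general $\nu$, the matrix $[K]_N$ is congruent to the Hankel matrix formed from the same polynomials. By the recurrence for the discrete Chebyshev polynomials, the leading minors $D_j$ of that matrix satisfy
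$$D_j=D_{j-1}\prod_{i=1}^j\frac{i^2(\nu^2-i^2)}{4i^2-1},\qquad D_0=1 .$$
This is a polynomial identity valid for all large integers $\nu$, and hence for all $\nu$. So $[K]_N$ is positive definite.

For large $t$ the scalar equation has exactly $N$ conjugate points in $(-t,t)$, and $|K(t,-t)|\to\infty$ as $t\to\infty$. Thus, as a statement about the Jacobi equation, Proposition \ref{rauch} fails for index $N$. The loss grows with the ratio between the length of the segment and the scale of its curvature. This is how $\Lambda$ enters the proof of Theorem \ref{growth}.

\end{document}
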